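\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Rest}{E_{Rest}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}

\title{Maintaining Directed Expander Decompositions\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains an expander decomposition of a directed, capacitated graph in almost-linear total time, for every value of the expansion parameter $\phi$. The graph may undergo edge deletions, vertex splits and self-loop insertions. The partition is only ever refined, and the bound on the removed edges holds for the entire update sequence.

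For a parameter $L$, the decomposition has quality $\gamma=(\log m)^{O(L^2)}$ and the total time is $m^{1+1/L+o(1)}\gamma$. This gives polylogarithmic quality in time $O(m^{1+\epsilon})$ for every constant $\epsilon>0$, and quality $m^{o(1)}$ in time $m^{1+o(1)}$. The previous algorithms for directed graphs, by Hua, Kyng, Probst Gutenberg and Wu and by Sulser and Probst Gutenberg, have a factor $1/\phi^2$ in their run-time and use randomization to reach polylogarithmic quality.

Along the way, we obtain a deterministic, fully dynamic tree cut sparsifier for capacitated graphs with polylogarithmic quality and amortized update time $O(m^\epsilon)$.
\end{abstract}

\section{Introduction}

An expander decomposition removes a small part of a graph so that the remaining components are well connected. It is a basic tool for static problems such as Laplacian solving \cite{ST04} and maximum flow \cite{BBST24}, and for dynamic problems on connectivity, cuts and distances \cite{BPS20,GRST21}.

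Dynamic applications work best with a decomposition that changes monotonically. Hua, Kyng, Probst Gutenberg and Wu \cite{HKPW23} showed how to maintain one in which clusters are split but never merged, and their technique became the starting point for the data structure behind decremental min-cost flow \cite{BCK24}. Their run-time, however, grows quadratically with the inverse of the expansion parameter. In this article, we remove this dependence.

\subsection{Expanders and Expander Decompositions}

Let $G=(V,E)$ be a directed multi-graph with capacities $c_e>0$ and vertex weights $d(v)\ge0$. For $S\subseteq V$, we write $\partial^+S$ and $\partial^-S$ for the edges leaving and entering $S$, and $\partial S$ for their union.

\begin{definition}[Expander]
$G$ is a \emph{$(d,\phi)$-expander} if $c(\partial^+S)\ge\phi\min\{d(S),d(V\setminus S)\}$ for all $S\subseteq V$. For undirected graphs, $\partial S$ replaces $\partial^+S$. If capacities are $1$ and $d$ is the degree, we call $G$ a \emph{$\phi$-expander}.
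\end{definition}

\begin{definition}[Expander Decomposition]\label{def:ed}
Let $D\ge d(V)$. A partition $\cX$ of $V$ into \emph{clusters} and an edge set $\Rest$ form a \emph{$\phi$-decomposition of quality $\gamma$} if (1) the clusters are the strongly connected components of $G\setminus\Rest$, (2) each cluster induces a $(d,\phi/\gamma)$-expander in $G\setminus\Rest$, and (3) $c(\Rest)\le\phi D$.
\end{definition}

An \emph{update} deletes an edge, inserts a self-loop, increases a vertex weight, or splits a vertex. A split of $v$ creates a vertex $v'$ of weight zero and moves a given set of edge endpoints from $v$ to $v'$. In particular, it may turn a self-loop into an ordinary edge. The \emph{size} of an input is the number of initial vertices and edges, plus the number of updates, plus the number of moved endpoints.

A dynamic decomposition is \emph{monotone} if two conditions hold. First, $\cX$ changes only by splitting clusters and by adding $v'$ to the cluster of $v$. Second, no edge ever leaves $\Rest$, so edges that are later deleted from $G$ still count in (3).

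\subsection{The Cost of Small \texorpdfstring{$\phi$}{phi}}

Directed expander decompositions were introduced in \cite{BPS20}. For unit capacities and degree weights, the main theorem of \cite{HKPW23} maintains a monotone decomposition of quality $\gamma=(\log m)^{4^{O(L)}}$ in randomized total time $\tilde O(m^{1+1/L}\gamma/\phi^2)$. Its deterministic variant has quality $m^{o(1)}$ and takes time $m^{1+o(1)}/\phi^2$.

Sulser and Probst Gutenberg \cite{SP24} improved this for edge deletions. Their randomized algorithm has polylogarithmic quality, takes time $\tilde O(m/\phi)$ to initialize, and spends amortized time $\tilde O(1/\phi^2)$ per deletion. Fleischmann, Li and Li \cite{FLL25} handle capacities in time $\tilde O(m/\phi)$, but only for static graphs. The recent refining decomposition of \cite{PSZZ26} is undirected and also pays a polynomial in $1/\phi$.

Thus, at $\phi=m^{-1/2}$, the known bounds for deleting all edges of a directed graph are quadratic. The reason is that these algorithms route flow explicitly, along paths of length about $1/\phi$. In \emph{undirected} graphs, dynamic tree cut sparsifiers \cite{GRST21,BCK24} locate sparse cuts at every scale, up to a factor $m^{o(1)}$. They cannot see a cut that is sparse in only one direction.

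\subsection{Our Contributions}

\begin{theorem}[Deterministic Dynamic Expander Decomposition]\label{thm:main}
Let $G$ be a directed, capacitated graph undergoing updates. Suppose we are given a bound $m$ on the size of the input, a bound $D>0$ on $d(V)$ that holds at all times, any $\phi>0$, and an integer $1\le L\le\sqrt{\log m}$.

Then a deterministic algorithm maintains a monotone $\phi$-decomposition of quality $\gamma=(\log m)^{O(L^2)}$ in total time $m^{1+1/L+o(1)}\gamma$.
\end{theorem}

The run-time depends neither on $\phi$ nor on the range of the capacities. In the setting of \cite{HKPW23}, the theorem reads as follows.

\begin{corollary}\label{cor:main}
Let $G$ be an unweighted $m$-edge graph, directed or undirected, undergoing $\tilde O(m)$ edge deletions, self-loop insertions and vertex splits, where each split moves at most half of the endpoints at the vertex. For every $\phi\in(0,1)$, one can deterministically maintain a monotone decomposition into $(\phi/\gamma)$-expanders with $|\Rest|\le\phi m$, where either
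\begin{enumerate}
\item $\gamma=(\log m)^{O(1/\epsilon^2)}$ and the total time is $O(m^{1+\epsilon})$, for any constant $\epsilon\in(0,1)$, or
\item $\gamma=m^{o(1)}$ and the total time is $m^{1+o(1)}$.
\end{enumerate}
In the undirected case, $\Rest$ is the set of all edges that have ever joined two clusters.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:halving}, applied to the degrees, $\tilde O(m)$ endpoints are moved in total. Let $d(v)$ count the endpoints that have ever been at $v$. Then $d(v)\ge\deg(v)$ and $D=\tilde O(m)$. Apply Theorem~\ref{thm:main} with $\phi m/D$ in place of $\phi$, and with $L=\lceil2/\epsilon\rceil$ or $L=\lceil\log^{1/3}m\rceil$. Replace an undirected edge by two opposite arcs. If it joins two clusters, then by (1) one of these arcs is in $\Rest$.
\end{proof}

\paragraph{What Remains Open.} The ideal statement would combine a \emph{fixed} polylogarithmic quality with time $m^{1+o(1)}$. We do not prove this: our exponent depends on $\epsilon$, and in time $m^{1+o(1)}$ we only reach $(\log m)^{f(m)}$, for an arbitrarily slowly growing $f$. For $\phi\ge1/\operatorname{polylog}m$ and edge deletions, the randomized algorithm of \cite{SP24} remains faster. Also, \cite{HKPW23} splits only along cuts that are individually sparse, whereas our cuts are sparse only in aggregate.

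\subsection{Techniques}

Scale the instance so that the total weight is about $m$ and the target expansion is about $1$.

\paragraph{Certifying Expansion by Balanced Weights.} Suppose that edge weights $w\le c$ are \emph{balanced}, meaning that every cut has comparable weight in its two directions. If $w$ is also an undirected expander, then $G$ is a directed expander. Certificates of this kind appear in \cite{LTW23}. Both conditions can be tested on a tree cut sparsifier of $w$, and no flow has to be routed.

To keep the weights balanced, we use the weight and energy functions of Li \cite{Li26}, who builds on the dual interior point method of \cite{BCK24}. The weight of an edge is a function of the potential difference across it. Shifting the potential on one side of an unbalanced cut decreases the energy.

\paragraph{Stretching Sparse Cuts.} Balanced weights need not expand, even if $G$ does. We therefore add a second kind of step. If a cut is sparse with respect to $w$, we slightly lengthen its edges in both directions. This raises their weights and costs a little energy. Every vertex on the smaller side receives \emph{credit} equal to the added length.

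Changes of potential cancel around cycles, but added lengths do not. Hence a vertex with logarithmic credit is far, in round-trip distance, from a constant fraction of its cluster. At that moment we grow a ball around it \cite{LR99,GVY96} and split the ball off. Credits thus stay logarithmic, so only $\tilde O(m)$ energy is ever supplied. This one budget pays for the balancing steps and for the cut edges. Neither charge involves $\phi$.

\paragraph{Tree Cut Sparsifiers of Polylogarithmic Quality.} The quality of the sparsifier determines $\gamma$, so we need a more accurate one than was known. As in \cite{BCK24}, we maintain a hierarchy of decompositions under deletions and handle insertions by recursing on a small core graph \cite{Mad10}. We make two changes.

First, the cut weight only halves from one level of the hierarchy to the next, as in the static construction of \cite{LRW25}, and we contract clusters only once every $(\log m)/L$ levels. The losses then multiply $O(L)$ times.

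Second, each terminal of the core graph receives an artificial weight on every level. A capacity in the core graph can then double only by using up a fixed share of that level's budget, which keeps the number of changes small.

\paragraph{The Base Case.} The hierarchy needs monotone undirected decompositions, but only for $\phi\approx m^{-1/L}$. Here a polynomial dependence on $1/\phi$ is affordable, and we give a short deterministic algorithm.

\subsection{Applications}

\paragraph{Application \#1: Strongly Connected Components and Balanced Cuts.} For unit capacities and $\phi<1/D$, the set $\Rest$ stays empty. Thus Theorem~\ref{thm:main} contains the deterministic $m^{1+o(1)}$-time algorithm for decremental strongly connected components of \cite{BCK24} as a special case.

More generally, fix $d$, let $D=d(V)$, and take $\phi=B/D$ for a threshold $B$. While some cluster has weight above $3D/4$, every cut whose sides both weigh at least $D/3$ has capacity at least $B/(12\gamma)$ in each direction. Once no such cluster exists, some prefix of a topological order of the clusters has weight in $[D/8,7D/8]$. All edges entering it lie in $\Rest$, so their capacity is at most $B$. This is a bicriteria approximation of directed balanced cut under deletions.

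\paragraph{Application \#2: Directed Expander Hierarchies.} Directed expander hierarchies were introduced for static graphs in \cite{BBST24}. We can maintain one under deletions. Write $\deg_F(v)$ for the capacity of the edges of $F$ at $v$.

\begin{corollary}
Let $G$ undergo edge deletions and have integer capacities of total value $W\le m^{O(1)}$. In total time $m^{1+1/L+o(1)}\gamma$, we can maintain growing sets $E=F_0\supseteq F_1\supseteq\dots\supseteq F_h=\emptyset$, with $h=O(\log m)$, such that every strongly connected component of $G\setminus F_i$ is a $(\deg_{F_{i-1}},1/(8\gamma))$-expander.
\end{corollary}
\begin{proof}
Let $h=\lceil\log W\rceil+1$. For $1\le i\le h$, run Theorem~\ref{thm:main} on $G\setminus F_{i+1}$ with weights $\deg_{F_{i-1}}$, bound $D=4W/2^i$ and $\phi=1/8$. Here $F_{h+1}=\emptyset$, and $F_i$ is the union of the sets $\Rest$ of the instances $j\ge i$. Pass changes between the instances until none is pending. While all bounds $D$ are respected, $c(F_i)\le\sum_{j\ge i}W/2^{j+1}\le W/2^i$, which in turn implies that they remain respected. Each instance receives $O(m)$ updates.
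\end{proof}

\paragraph{Application \#3: Tree Cut Sparsifiers.} Theorem~\ref{thm:forest} maintains a tree cut sparsifier of a fully dynamic, capacitated, undirected graph. It is deterministic, has polylogarithmic quality, and takes amortized update time $O(m^\epsilon)$. The deterministic structure of \cite{BCK24} has quality and update time $2^{O(\log^{5/6}m\log\log m)}$. A trade-off like ours was obtained in \cite{GHK26} with a randomized hierarchy of $j$-trees.

\section{Preliminaries}

\paragraph{Conventions.} Logarithms are to base $2$, and $m$ exceeds a sufficiently large constant. Arithmetic operations have unit cost. The volume $\vol(S)$ is the sum of the degrees in $S$. Partitions are stored explicitly.

\paragraph{Static Cuts and Pruning.} We use two results on simple, unweighted, undirected graphs. The first is Chuzhoy's algorithm for Minimum Balanced Cut with Certificate.

\begin{theorem}[\cite{Chu23}]\label{thm:static}
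Given a graph $\Gamma$ with $n$ edges and $\psi\in(0,1)$, a deterministic algorithm computes in time $n^{1+o(1)}/\psi$ a vertex set $A$ with $|\partial A|=O(\psi n\log^9n)$ such that either $A$ and its complement both have volume at least $2n/3$, or $\vol(A)\ge4n/3$ and $\Gamma[A]$ is a $\psi$-expander.
\end{theorem}

\begin{theorem}[\cite{SW19}]\label{thm:prune}
Let a $\psi$-expander with $n$ edges undergo $k\le\psi n/10$ edge deletions. In total time $O(k\log n/\psi^2)$, a deterministic algorithm maintains a growing vertex set $P$ of initial volume at most $8k/\psi$ such that the current graph without $P$ is a $\psi/6$-expander.
\end{theorem}

\paragraph{Charging the Smaller Side.} We use the following standard bound several times.

\begin{lemma}\label{lem:halving}
Consider a family of non-negative integers that are initially zero. An operation increments a member, decrements a member, or splits a member $a+b$ into $a$ and $b$. If there are at most $N\ge2$ increments, then $\min\{a,b\}$, summed over all splits, is $O(N\log N)$.
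\end{lemma}
\begin{proof}
The sum of $a\log a$ over all members is non-negative. An increment raises it by $O(\log N)$, a decrement does not raise it, and a split lowers it by at least $\min\{a,b\}$.
\end{proof}

\section{Undirected Decompositions at High Conductance}

This section proves the base case. It allows insertions, provided that they stay inside a cluster.

\begin{lemma}\label{lem:base}
Let $G$ be an unweighted, undirected, loopless multi-graph with integer vertex weights $\mu(v)\ge\max\{1,\deg(v)\}$, initially forming one cluster. Updates arrive in batches. An update deletes an edge, increases a weight, adds a vertex to a cluster, or inserts an edge inside a cluster. Let $N$ bound the total weight and the number of updates, and let $\phi\in(0,1)$.

A deterministic algorithm splits clusters, initially and after each batch, until every cluster induces a $(\mu,\Omega(\phi/\log^{10}N))$-expander. The splits separate at most $\phi N$ edges in total, and the total time is $N^{1+o(1)}/\phi^4$.
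\end{lemma}

Let $\varphi=\phi/(C\log N)\le1/100$ for a large constant $C$. Choose $\psi=\Theta(\varphi/\log^9N)$, with $\psi\le\varphi$, so that Theorem~\ref{thm:static} gives $|\partial A|\le\varphi n$ whenever $n\le N$. We split a cluster $X$ only along cuts with at most $4\varphi\min\{\mu(S),\mu(X\setminus S)\}$ edges. By Lemma~\ref{lem:halving}, at most $\phi N$ edges are then separated. Below, degrees and boundaries refer to $G[X]$.

\paragraph{Epochs.} Each cluster $X$ is handled in epochs. Let $n=\mu(X)$ at the start of an epoch. We count the updates to $X$, the weight added to $X$, and the weight split off from $X$. As soon as this count exceeds $\psi n/2000$, a new epoch starts on the current cluster. Every piece that is split off starts its own epoch. A cluster with one vertex needs no work.

\paragraph{The Core.} At the start of an epoch, obtain a simple graph $\Gamma$ from $G[X]$ by subdividing every edge and attaching $\mu(v)-\deg(v)$ leaves to each $v$. It has $n$ edges and is bipartite, with $X$ as one side. Compute $A$ by Theorem~\ref{thm:static}. The set $A\cap X$ cuts at most $\varphi n$ edges of $G[X]$, and $|\vol_\Gamma(A)-2\mu(A\cap X)|\le\varphi n$. The same holds for the complement of $A$.

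In the first outcome of the theorem, both sides of this cut weigh at least $0.32n$. We split along it and start two new epochs.

In the second outcome, $\Gamma[A]$ is a $\psi$-expander with at least $0.66n$ edges, and we run Theorem~\ref{thm:prune} on it. When an edge of $G[X]$ is deleted, we delete its two halves. When a vertex leaves $X$, we delete its edges. This causes at most $\psi n/1000$ deletions per epoch.

For $v\in X$, let $\nabla(v)\le\mu(v)$ be its degree in the pruned expander, or zero if it is not in it. These numbers only decrease, and $\nabla(X)\ge0.65n\ge0.64\mu(X)$. Any $S\subseteq X$ extends to a cut of the pruned expander by placing each auxiliary vertex with one of its neighbors. Therefore
\begin{equation}\label{eq:core}
|\partial S|\ge\tfrac\psi6\min\{\nabla(S),\nabla(X\setminus S)\}.
\end{equation}

\paragraph{Heights.} We attach the rest of $X$ to the core by a local balancing rule in the spirit of \cite{AL93,SW19}. Put $\Delta=\lceil2/\varphi\rceil$, $J=\lceil2\ln(2N)/\varphi\rceil$ and $\Lambda=J\Delta+1$. Every vertex has a height $y_v\in\{0,\dots,\Lambda\}$, initially $0$. An edge $uv$ carries flow $f(y_u-y_v)$ from $u$ to $v$, where $f(z)$ is $z/\Delta$ truncated to $[-1,1]$. Let $\out(v)$ be the net flow leaving $v$, and let $\sigma(v)=\varphi(\mu(v)-6\nabla(v))$. We apply the following \emph{moves} as long as possible:
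\begin{itemize}
\item if $y_v<\Lambda$ and $\out(v)<\sigma(v)-\varphi\mu(v)/2$, increment $y_v$;
\item if $y_v>0$ and $\out(v)>\sigma(v)+\varphi\mu(v)/2$, decrement $y_v$.
\end{itemize}
If afterwards some vertex has height $\Lambda$, we split off the set given by the next claim and resume.

\begin{claim}
If no move applies and $y_v=\Lambda$, we can find a non-empty set $S$ with $\mu(S)\le\mu(X)/2$ and $|\partial S|\le3\varphi\mu(S)$ in time $O(\mu(S)\log N)$.
\end{claim}
\begin{proof}
For $t\ge1$, let $S_t$ be the component of $v$ among the vertices of height at least $t$. Every edge of $\partial S_t$ carries flow outwards. Since no height can be decremented,
\[0\le\out(S_t)\le\varphi\bigl(\tfrac32\mu(S_t)-6\nabla(S_t)\bigr).\]
Hence $\frac34\mu(S_t)\le\mu(S_t)-\nabla(S_t)\le\mu(X)-\nabla(X)\le0.36\mu(X)$, and so $\mu(S_t)\le\mu(X)/2$.

As $(1+\varphi)^J\ge2N$, some $t>\Delta$ satisfies $\mu(S_{t-\Delta})\le(1+\varphi)\mu(S_t)$. At most $\varphi\mu(S_t)$ edges of $\partial S_t$ end in $S_{t-\Delta}$. The others carry one unit each, so there are at most $\frac32\varphi\mu(S_t)$ of them. Thus $|\partial S_t|\le3\varphi\mu(S_t)$.

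Grow a set $S$ from $v$ by always adding a highest neighbor, and stop once $|\partial S|\le3\varphi\mu(S)$. The search passes through $S_t$ unless it stops earlier, so $S\subseteq S_t$.
\end{proof}

\paragraph{Analysis (Correctness).} When the process stops, no height is $\Lambda$ and none can be incremented. So every $S\subseteq X$ satisfies $|\partial S|\ge\out(S)\ge\varphi(\mu(S)/2-6\nabla(S))$. Let $\mu(S)\le\mu(X)/2$. If $\nabla(S)\le\mu(S)/24$, then $|\partial S|\ge\varphi\mu(S)/4$. Otherwise, since $\nabla(X\setminus S)\ge0.14\mu(X)$, inequality \eqref{eq:core} gives $|\partial S|\ge\psi\mu(S)/144$.

\paragraph{Analysis (Run-time).} Consider
\[\Psi=\sum_{uv\in E(G[X])}\int_0^{y_u-y_v}f(z)\,dz-\sum_{v\in X}\sigma(v)y_v.\]
Its derivative in $y_v$ is $\out(v)-\sigma(v)$, and $f$ is $1/\Delta$-Lipschitz. So a move at $v$ lowers $\Psi$ by at least $\varphi\mu(v)/2-\mu(v)/(2\Delta)\ge\varphi\mu(v)/4$. It takes time $O(\mu(v))$.

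Initially $\Psi=0$, and always $\Psi\ge-2\Lambda n$. Inserting an edge raises $\Psi$ by at most $\Lambda$, and splitting off $S$ raises it by at most $\Lambda\mu(S)$. No other change raises it. All moves of an epoch therefore take time $O(\Lambda n/\varphi)$, and the whole epoch takes time $nN^{o(1)}/\phi^3$.

The size $n$ of each epoch after the first is bounded either by a constant times the lighter side of the split that started it, or by $O(1/\psi)$ times the count that ended its predecessor. By Lemma~\ref{lem:halving}, these sizes sum to $O(N\log N/\psi)$. This proves Lemma~\ref{lem:base}.

\section{Maintaining Cut Forests via Batching}

In this section, graphs are undirected and loopless, with edge weights $w$. We use the following form of a tree cut sparsifier.

\begin{definition}[Cut Forest]
Let $T$ be a rooted forest that has the vertices of $G$ among its leaves. Each node $a$ has a capacity $u_a\in[0,\infty]$, which is zero for roots. Let $C_a$ be the set of vertices of $G$ in the subtree of $a$. We call $T$ a \emph{cut forest of quality $\alpha$} if
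\begin{enumerate}
\item[(F1)] $w(\partial C_a)\le u_a$ for every node $a$, and
\item[(F2)] the indicator of every $S\subseteq V$ extends to a $0/1$-coloring of $T$ of cost at most $\alpha\,w(\partial S)$. The cost is the total capacity of the nodes whose color differs from that of their parent.
\end{enumerate}
\end{definition}

We also need to lengthen all edges of a cut without listing them. To this end, every edge has a \emph{length} $z_e$, which is zero when it is inserted.

\begin{theorem}\label{thm:forest}
Let $G$ be an initially empty graph undergoing vertex insertions, edge insertions and edge deletions. Suppose it always has at most $n\le m$ vertices and at most $n$ edges, with weights in $[m^{-O(1)},m^{O(1)}]$. Let $1\le L=O(\sqrt{\log m})$ and $\delta\in(0,1)$. A deterministic data structure explicitly maintains a cut forest of depth $O(L\log m)$ and quality $\alpha=(\log m)^{O(L^2)}$, and supports the following.
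\begin{itemize}
\item $\textsc{Push}(a,\eta)$, for $\eta>0$ with $\eta u_a\le\delta$, increases the lengths by a vector $\Delta z\ge0$ such that $\Delta z_e\ge\eta$ for all $e\in\partial C_a$ and $\sum_ew_e\Delta z_e\le\eta u_a$. It does not affect the forest.
\item $\textsc{Read}(e)$ returns $z_e$.
\item Estimates $\bar z_e\in[z_e-\delta/w_e,\,z_e]$ are maintained explicitly.
\end{itemize}
Any $t$ operations take total time $(n+t)\,m^{6/L+o(1)}(\log m)^{O(L)}$.
\end{theorem}

By scaling, we may assume that all weights are at least $1$ and that their sum is at most $W$, where $m\le W\le m^{O(1)}$. Put
\[s=\lceil(\log m)/L\rceil,\qquad K=2^s,\qquad h=\lceil\log W\rceil+1,\qquad W_i=W/2^i.\]

\subsection{A Hierarchy for Edge Deletions}

Let $H$ be a graph with the above bounds that undergoes only edge deletions. In addition, up to $2k$ of its vertices are declared \emph{terminals} over time, where $k\le n$. Let $\tau_i=W_{i-1}/(2k)$ if $k\ge1$ and this number is at least $1$, and let $\tau_i=0$ otherwise.

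\begin{lemma}\label{lem:hier}
In total time $nK^5m^{o(1)}$, we can maintain partitions $\cP_0,\dots,\cP_h$ and vertex weights $d_1\ge\dots\ge d_h$ with the following properties.
\begin{enumerate}
\item $\cP_0$ consists of singletons, $\cP_{i-1}$ refines $\cP_i$, and each $\cP_i$ changes only by splits.
\item Each $d_i(v)$ starts from zero and grows in steps of size at least $1$. We have $d_i(V)\le3W_{i-1}$, and $d_i(v)\ge\tau_i$ for every terminal $v$.
\item The clusters form a cut forest of quality $\alpha_0=(\log m)^{O(L)}$, in which $X\in\cP_{i-1}$ has capacity $d_i(X)$ and the clusters of $\cP_h$ are the roots.
\end{enumerate}
\end{lemma}

\paragraph{The Algorithm.} Each level $i\ge1$ runs one instance of Lemma~\ref{lem:base}, which defines $\cP_i$. Put $\sigma_i=W_i/(4n)$. Let $F_0$ be the initial edge set. For $i\ge1$, let $F_i$ consist of the edges of weight less than $\sigma_i$ and all edges ever separated by an instance of level at least $i$. Deleted edges remain in these sets. Thus $F_0\supseteq F_1\supseteq\dots\supseteq F_h$. Define
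\[d_i(v)=w(\{e\in F_{i-1}:v\in e\})+\tau_i\cdot[v\text{ is a terminal}].\]

Let $p=p(i)$ be the largest multiple of $s$ below $i$. The instance of level $i$ runs on a graph $\Gamma_i$ whose vertices are the clusters of $\cP_p$. It has $\lfloor w_e/\sigma_i\rfloor$ copies of each current edge $e\notin F_i$ that joins two of these clusters. The weight $\mu(X)$ of a vertex of $\Gamma_i$ is raised whenever necessary to reach $\nu(X)=\sum_{v\in X}\nu(v)$, where
\[\nu(v)=1+\Bigl\lfloor\frac{nK\,d_i(v)}{W_i}\Bigr\rfloor+\sum_{e\in F_p:\,v\in e}\lfloor w_e/\sigma_i\rfloor.\]

When a cluster of $\cP_p$ splits, the part with fewer vertices becomes a new vertex of $\Gamma_i$, in the same cluster as the other part. Its edges are deleted and re-inserted, and the edges between the two parts are inserted. The instance uses the parameters $N=CnK\log m$, for a large constant $C$, and $\phi=n/(2N)$.

After each operation on $H$, we repeatedly pick an instance that is out of date and give it all its pending changes as one batch, until none is out of date.

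\paragraph{Analysis (Budgets).} The endpoints of a current edge can be separated in $\cP_i$ only while the edge is in $F_i$ or has copies in $\Gamma_i$. In the second case it joins $F_i$. So all current edges between clusters of $\cP_i$ lie in $F_i$. In particular, every insertion into $\Gamma_i$ stays inside a cluster, and $\mu$ dominates the degrees.

We show by induction over the batches that $w(F_i)\le W_i$ for all $i$. If this holds before a batch, then $d_i(V)\le3W_{i-1}$. Since $W_p\le KW_i$, we get $\nu(V)\le n+6nK+8nK$. A vertex is in the smaller part of a split of $\cP_p$ at most $\log n$ times. Hence the total weight of $\Gamma_i$ and its number of updates, including the present batch, are at most $N$.

The instance therefore separates at most $n/2$ copies in total. They represent edges of weight at most $n\sigma_i=W_i/4$. It follows that $w(F_i)\le W_i/4+\sum_{j\ge i}W_j/4\le W_i$, which completes the induction. Because the budgets are finite, the process terminates. Also $F_h=\emptyset$, since $W_h<1$.

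Suppose now that all instances are up to date. If $p(i+1)=i$, then $\cP_i$ refines $\cP_{i+1}$ by construction. Otherwise, both levels partition the clusters of the same $\cP_p$. Each cluster of $\cP_i$ is connected in $\Gamma_i$ by edges outside $F_i\supseteq F_{i+1}$, so it lies in one cluster of $\cP_{i+1}$. This proves the first two properties.

Each instance takes time $N^{1+o(1)}/\phi^4=nK^5m^{o(1)}$. To maintain the forest, its capacities, and the edge list $\partial X$ of every cluster, we carry out the splits from the lowest level upwards and scan the part with fewer vertices. Each vertex is scanned $O(\log n)$ times per level.

\paragraph{Analysis (Quality).} Property (F1) holds because $\partial X\subseteq F_{i-1}$ for $X\in\cP_{i-1}$. For (F2), define
\[\|S\|_i=\sum_{Y\in\cP_i}\min\{d_i(Y\cap S),d_i(Y\setminus S)\}.\]
If $S$ is a union of clusters of $\cP_p$, then Lemma~\ref{lem:base} gives
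\[w(\partial S)\ge\sigma_i\cdot\Omega\Bigl(\frac{\phi}{\log^{10}m}\Bigr)\cdot\frac{nK}{W_i}\,\|S\|_i\ge\frac{\|S\|_i}{\beta}\qquad\text{for some }1\le\beta=O(\log^{11}m).\]
This covers all sets $S$ when $p=0$.

For $p>0$ and arbitrary $S$, form $S'$ by moving every cluster of $\cP_p$ to the side of $S$ that holds most of its $d_p$-weight. Then $d_p(S\triangle S')=\|S\|_p$. An edge of $\partial S'\setminus\partial S$ lies in $F_p\subseteq F_{p-1}$ and has an endpoint in $S\triangle S'$. So $w(\partial S')\le w(\partial S)+\|S\|_p$. Using $d_i\le d_p$, we obtain
\[\|S\|_i\le\|S'\|_i+\|S\|_p\le\beta\,w(\partial S)+(\beta+1)\|S\|_p.\]
By induction, $\|S\|_i\le(3\beta)^{\lceil i/s\rceil}w(\partial S)$ for all $S$.

Now color each $Y\in\cP_i$, for $i\ge1$, by its $d_i$-majority. Suppose $X\in\cP_{i-1}$ and its parent $Y$ have different colors. Every vertex of $X$ then disagrees with $X$ or with $Y$, and the former is impossible for $i=1$. As $d_i\le d_{i-1}$ for $i\ge2$, the cost of the coloring is at most
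\[2\sum_{i=1}^h\|S\|_i\le2h(3\beta)^{\lceil h/s\rceil}w(\partial S).\]
Since $h/s=O(L)$, Lemma~\ref{lem:hier} follows.

\subsection{Insertions}

Let $k=\lfloor n/K\rfloor$. We rebuild the data structure at every $(k+1)$-st update and call the time between two rebuilds a \emph{phase}. The edges present at the start of a phase are \emph{old}. They form the graph $H$, on which we run Lemma~\ref{lem:hier}.

Edges inserted during the phase are \emph{new}, and their endpoints become terminals. An inserted vertex is a terminal that forms a one-node tree. If $k=0$, the hierarchy itself is the required forest, and the recursion below stops.

\paragraph{The Core Graph.} A node of the hierarchy is a \emph{core node} if it contains a terminal. The core graph $G'$ has a vertex for each core node. It contains all new edges, attached to the leaves that represent their endpoints.

In addition, every non-root core node $X\in\cP_{i-1}$ has a \emph{core edge} to its parent, of weight $w'_X\in[d_i(X),4d_i(X)]$. An edge of weight zero is omitted. We set $w'_X=2d_i(X)$ at creation, and \emph{reset} it to this value whenever it is outside the allowed interval after an update. When a core node splits, the part with more terminals inherits its vertex in $G'$.

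\begin{claim}\label{clm:recourse}
The graph $G'$ has $O(kh)$ vertices and edges, its weights are at least $1$ and sum to at most $25W$, and it receives $O(kh^2)$ updates per phase.
\end{claim}
\begin{proof}
Each level creates at most $2k$ vertices of $G'$. The total weight is at most $W+\sum_i12W_{i-1}\le25W$. This also holds in the middle of a group of changes if we perform deletions first.

Fix a level $i-1$. When both parts of a split contain terminals, we re-attach the core edges of the children of the part with fewer terminals. By Lemma~\ref{lem:halving}, this affects $O(k\log(2k))$ edges in total.

Consider a reset that increases $w'_X$. Since the previous reset or the creation, $d_i(X)$ has more than doubled. It started from a value of at least $\tau_i$, and its positive values are at least $1$. So it has grown by at least $\max\{\tau_i,1\}\ge W_{i-1}/(2k)$. Clusters only shrink, so this growth comes from increments of $d_i$ inside $X$. These total at most $3W_{i-1}$ over the disjoint clusters of the level. Hence there are at most $6k$ such resets.

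Every other reset at least halves $w'_X$. So each creation or increase is followed by $O(h)$ of them. Summing over the levels proves the claim.
\end{proof}

\paragraph{The Forest.} We maintain a cut forest $T'$ of $G'$ recursively, starting afresh in each phase. To obtain $T$, we detach every core node from its parent in the hierarchy and attach it, with capacity $\infty$, below its vertex in $T'$. For a node $a$ of $T'$, let $C'_a\subseteq V(G')$ be its set in $T'$, and let $C_a\subseteq V(G)$ be its set in $T$.

\begin{claim}\label{clm:cross}
If an old edge $e$ lies in $\partial C_a$, then $\partial C'_a$ contains the core edge of a node $X$ with $e\in\partial_HX$.
\end{claim}
\begin{proof}
The endpoints of $e$ lie in the same tree of the hierarchy. A vertex belongs to $C_a$ exactly if it has a core ancestor and its lowest one belongs to $C'_a$. So both endpoints have lowest core ancestors, and these are on different sides of $C'_a$. They lie on the tree path between the endpoints, and all nodes between them are core nodes. Some edge of this subpath, from a node $X$ to its parent, crosses $C'_a$. Exactly one endpoint of $e$ lies in $X$. Hence $X$ has positive capacity, and its core edge is present.
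\end{proof}

A new edge lies in $\partial C_a$ exactly if it lies in $\partial C'_a$. Together with the claim and $w(\partial_HX)\le w'_X$, this gives (F1) for the nodes of $T'$. A non-core node keeps its subtree and is not incident to a new edge, so it satisfies (F1) as well.

For (F2), color the hierarchy at cost at most $\alpha_0w(\partial_HS)$. The colors of the core nodes define a cut of $G'$ of weight at most $4\alpha_0w(\partial S)$. Extend this cut to a coloring of $T'$. If $T'$ has quality $\alpha'$, then $T$ has quality $5\alpha_0\alpha'$.

Since $K=2^{\Omega(\sqrt{\log m})}$, Claim~\ref{clm:recourse} shows that the size bound drops by a factor of at least $\sqrt K$ in each recursive call. The recursion thus has depth $O(L)$. The weight bound grows by a factor $25$ per call, so $h=O(\log m)$ throughout. The final quality is $(\log m)^{O(L^2)}$, and the depth of $T$ is $O(L\log m)$.

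\paragraph{Lengths.} Every node $X$ of the hierarchy has a counter $A_X$. A push on a non-core node $X$ adds $\eta$ to $A_X$. A push on a node of $T'$ is passed to the recursive structure, and any increase in the length of the core edge of $X$ counts as an increase of $A_X$.

By definition, the length of an old edge $e$ grows by every increase of $A_X$ that occurs while $e\in\partial_HX$. The length of a new edge is its length in $G'$. The two guarantees of $\textsc{Push}$ follow inductively from Claim~\ref{clm:cross} and from $w(\partial_HX)\le w'_X$.

The recursive structure uses accuracy $\delta'=\delta/(4h)$. We store $A_X$ as an offset plus the length of the current core edge of $X$, and we adjust the offset by a $\textsc{Read}$ whenever that edge is replaced. Using the estimated length instead gives an explicit value $\bar A_X$, with $0\le A_X-\bar A_X\le\delta'/w_e$ for all $e\in\partial_HX$.

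For each pair $(e,X)$ with $e\in\partial_HX$, we store a stamp $s_{e,X}$, initially the current value of $A_X$. To \emph{settle} the pair, we read $A_X$, add $A_X-s_{e,X}$ to $\bar z_e$, and set $s_{e,X}=A_X$. Thus
\[z_e=\bar z_e+\sum_{X:\,e\in\partial_HX}(A_X-s_{e,X}),\]
and the sum has at most $2h$ terms. This formula implements $\textsc{Read}$, in time $(\log m)^{O(L)}$ including the recursion.

We settle a pair when it ceases to exist, and whenever $\bar A_X\ge s_{e,X}+\delta'/w_e$. A heap at $X$ detects the latter event. Each term of the sum is then at most $2\delta'/w_e$, so $z_e-\bar z_e\le\delta/w_e$. New edges take their estimates from $G'$. At a rebuild, we set $\bar z_e=z_e$ for all edges.

\paragraph{Analysis (Run-time).} Apart from recursive calls and settlements triggered by a heap, a phase performs $nK^5m^{o(1)}\le(k+1)K^6m^{o(1)}$ elementary steps and reads. We charge them to its $k+1$ updates. The last, incomplete phase is covered by a start-up charge of $k+1$.

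By Claim~\ref{clm:recourse}, each phase generates $O(kh^2)$ updates and start-up charges at the next depth. So the charges grow by a factor $O(h^2)$ per depth, and they total $(n+t)(\log m)^{O(L)}$.

A settlement triggered by a heap at depth $j$ adds at least $\delta/O(h)^{j+1}$ to $w_e\bar z_e$. A push adds at most $\delta$ to $\sum_ew_ez_e$ at each depth. So there are $(\log m)^{O(L)}$ such settlements per push, amortized. As $K\le2m^{1/L}$, Theorem~\ref{thm:forest} follows.

\section{Maintaining Directed Expander Decompositions via Balancing}

We can now prove Theorem~\ref{thm:main}.

\paragraph{Normalization.} Give each vertex $v$ a number $\mu(v)$ of \emph{tokens}, equal to $1+\lceil m\,d(v)/D\rceil$ plus the number of edge endpoints that have ever been at $v$. Tokens never move or disappear, and there are at most $M=5m$ of them. Let $U=\phi D/(Cm\log^2m)$ for a large constant $C$, and put $\hat c_e=\min\{c_e/U,M^2\}$. An edge with $\hat c_e<1$ enters $\Rest$ as soon as it appears.

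Let $\alpha$ be the quality in Theorem~\ref{thm:forest}, applied with $M$ in place of $m$ and $6L$ in place of $L$.

\begin{lemma}\label{lem:norm}
We can maintain a monotone pair $(\cX,\Rest)$ with $\hat c(\Rest)=O(M\log^2M)$ such that the clusters are the strongly connected components of $G\setminus\Rest$, and each is a $(\mu,1/(4\alpha))$-expander there with respect to $\hat c$. The total time is $\alpha^2m^{1+1/L+o(1)}(\log m)^{O(L)}$.
\end{lemma}

This implies Theorem~\ref{thm:main}. No edge with $\hat c_e=M^2$ can enter $\Rest$, so $c(\Rest)=U\hat c(\Rest)\le\phi D$. Since $c\ge U\hat c$ and $\mu\ge md/D$, each cluster is a $(d,\phi/(4\alpha C\log^2m))$-expander. It remains to prove the lemma.

\paragraph{High-Level Algorithm.} Initially $\cX=\{V\}$. Every edge outside $\Rest$ starts out \emph{live}, and may later be \emph{dropped}. Live edges always lie inside clusters. We drop an edge only when it lies on no cycle of live edges. Consequently,
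\begin{equation}\label{eq:cycles}
\text{every cycle of $G\setminus\Rest$ consists of live edges.}
\end{equation}
Updates preserve this property. In particular, a cycle after a vertex split corresponds to a closed walk before it.

Each cluster $X$ is again handled in epochs. Let $N=\mu(X)$ at the start of an epoch. As soon as more than $N/100$ tokens have been added to or split off from $X$, a new epoch starts on the current cluster. Every piece that is split off starts its own epoch. Below, boundaries and distances refer to the live edges in $X$.

\paragraph{Initialization.} Put $R=M^2$ and $\delta=1/(20\alpha)$. Every vertex has a \emph{potential} $y_v$ and a \emph{credit} $r_v$, and every live edge has a \emph{stretch} $\ell_e$. All are zero at the start of an epoch. For $e=(u,v)$, define
\[x_e=\ell_e+y_u-y_v,\qquad w_e(x)=\frac1{1/\hat c_e+\max\{0,-x\}}.\]

We run two copies of Theorem~\ref{thm:forest}, with $n=O(N)$ and accuracy $\delta$, on the undirected graph of live non-loop edges in $X$. An edge is inserted with the weight $\bar w_e=w_e(x_e)$, evaluated at that moment. The copies receive the same updates and hence have the same forest.

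The lengths $z^1$ of the first copy bound the changes of potential differences. The lengths $z^2$ of the second copy implement the stretch: $\ell_e$ is a stored value plus $z^2_e$.

To \emph{refresh} an edge, we read $x_e$, fold $z_e^2$ into the stored value, and delete the edge from both copies. If $x_e<-R$, we drop it. Otherwise, we re-insert it with its new weight. Thus $1/(R+1)\le\bar w_e\le\hat c_e$.

\paragraph{Update.} A deleted edge is removed from both copies. A new self-loop has $\ell_e=0$. When $v$ is split, $v'$ inherits $y_v$ and $r_v$, and every live edge with a moved endpoint is refreshed, or inserted if it has just ceased to be a loop.

Let $b(S)=\bar w(\partial^+S)-\bar w(\partial^-S)$. Note that $b$ is additive over vertices. Vertices that have left $X$ stay in the data structures as isolated vertices, and we ignore them in the sets $C_a$. At the start of an epoch and after each update, we repeatedly apply the first applicable rule of the following list.
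\begin{enumerate}
\item \textbf{Refresh.} If $\bar w_e(\bar z^1_e+\bar z^2_e)\ge\delta$ for some edge $e$, refresh $e$.
\item \textbf{Cut.} If $r_v\ge16\ln M$ for some $v\in X$, find a set $B$ by Claim~\ref{clm:ball}. Add the side of $\partial B$ named there to $\Rest$, drop the other side, and split $B$ off.
\item \textbf{Balance.} If $|b(C_a)|>u_a/(2\alpha)$ for some node $a$, let $\eta=\delta/u_a$. Subtract $\eta\cdot\operatorname{sign}b(C_a)$ from the potentials on $C_a$, and call $\textsc{Push}(a,\eta)$ in the first copy.
\item \textbf{Stretch.} If $u_a<\min\{\mu(C_a),\mu(X\setminus C_a)\}$ for some node $a$, let $S$ be the lighter of these two sets and let $\eta=\delta/\mu(S)$. Add $\eta$ to the credits on $S$, and call $\textsc{Push}(a,\eta)$ in the second copy.
\end{enumerate}
In Rule 3 we have $u_a>0$, because $|b(C_a)|\le\bar w(\partial C_a)\le u_a$. We call applications of Rules 3 and 4 \emph{steps}.

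\paragraph{Analysis (Energy).} Define the \emph{energy} of a live edge as $\Phi_e=\int_{-2R}^{x_e}w_e(x)\,dx$, and let $\Phi$ be its sum over the live edges in $X$.

\begin{claim}\label{clm:step}
We always have $\Phi_e\ge\hat c_e\max\{0,x_e\}$. A balancing step lowers $\Phi$ by at least $5\delta^2$, and a stretching step raises it by at most $2\delta$.
\end{claim}
\begin{proof}
Every change of $x_e$ is bounded in absolute value by the simultaneous increase of $z^1_e+z^2_e$. Before a step, Rule 1 does not apply, so $\bar w_e(z_e^1+z_e^2)\le3\delta$. The step adds at most $\delta$ to this quantity. Hence $x_e$ stays within $4\delta/\bar w_e$ of its value at insertion.

In particular, $x_e\ge-R-4\delta(R+1)\ge-2R$, which gives the first statement. Moreover, $1/w_e(x)$ is $1$-Lipschitz and $\delta\le1/20$. So $|w_e(x)-\bar w_e|\le5\delta\bar w_e$ for all values $x$ traversed in a step. As $\sum_e\bar w_e|\Delta x_e|\le\delta$, the step changes $\Phi$ by at most
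\[\sum_e\bar w_e\Delta x_e+5\delta^2.\]
For a balancing step, the sum equals $-\eta|b(C_a)|\le-\delta/(2\alpha)=-10\delta^2$. For a stretching step, it is at most $\delta$.
\end{proof}

\begin{claim}\label{clm:budget}
In one epoch, the initial energy and all increases of $\Phi$ total $O(N\log M)$. There are $O(\alpha^2N\log M)$ steps, and at most as many applications of Rule 1.
\end{claim}
\begin{proof}
A stretching step gives credit $\eta$ to the vertices holding $\mu(S)$ tokens, that is, $\delta$ in total when counted per token. By the order of the rules, no credit exceeds $16\ln M+1$. The epoch sees at most $1.01N$ tokens. So there are $O(N\log M/\delta)$ stretching steps, and they add $O(N\log M)$ energy.

Each of the $O(N)$ edges of the epoch enters with $x_e=0$ and energy $\ln(1+2R\hat c_e)=O(\log M)$. Removing an edge does not raise $\Phi$. Neither a vertex split nor a refresh changes any $x_e$. This proves the energy bound. Since $\Phi\ge0$, there are $O(N\log M/\delta^2)$ balancing steps.

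Finally, each application of Rule 1 discards at least $\delta$ from $\sum_e\bar w_e(z_e^1+z_e^2)$, and each step adds at most $\delta$.
\end{proof}

In particular, $1+\Phi<M^2=R$ at all times.

\paragraph{Analysis (Cutting).} Let $(S_t,\eta_t)$ be the stretching steps of the epoch so far. We regard a vertex created by a split as a member of every earlier $S_t$ that contained the vertex it came from. Then $r_v=\sum_{t:v\in S_t}\eta_t$, and $\ell_e\ge\sum_{t:e\in\partial S_t}\eta_t$ for every live edge. Potentials cancel along a closed walk $Z$ of live edges, so
\begin{equation}\label{eq:walk}
\sum_{e\in Z}x_e=\sum_{e\in Z}\ell_e\ge2\sum_{t:\;Z\text{ meets both sides of }S_t}\eta_t\ge0.
\end{equation}

This justifies the drops. Put $\lambda_e=\max\{0,x_e\}$. We have $\sum_e\lambda_e\le\Phi<R$, so by \eqref{eq:walk} an edge with $x_e<-R$ lies on no live cycle. An edge dropped by Rule 2 lies on none either, since all live edges that cross the cut in the opposite direction have just entered $\Rest$.

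\begin{claim}\label{clm:ball}
If $r_v\ge16\ln M$, we can find a set $B\ni v$ with $\mu(B)\le0.9\mu(X)$ such that one of the sides $\partial^+B$ and $\partial^-B$ has $\hat c$-capacity at most $1+\Phi(B)$. Here $\Phi(B)$ is the energy of the live edges with an endpoint in $B$. This takes $\tilde O(\mu(B))$ elementary steps and reads.
\end{claim}
\begin{proof}
Let $Q$ be the set of tokens that were present at the start of the epoch and are still in $X$. Then $|Q|\ge0.99N$, while every $S_t$ contains at most $0.505N$ of them. For a token $q\in Q$, let $\rho_q\le r_v$ be the sum of $\eta_t$ over the sets $S_t$ that contain $v$ but not $q$. We have $\sum_q\rho_q\ge r_v(|Q|-0.505N)$. If $g$ tokens have $\rho_q\ge r_v/4$, then
\[g+\tfrac14(|Q|-g)\ge|Q|-0.505N,\qquad\text{so}\qquad g\ge0.3N.\]

Measure distances with the lengths $\lambda$. By \eqref{eq:walk}, a vertex $u$ holding such a token has $\dist(v,u)+\dist(u,v)\ge r_v/2\ge8\ln M$. So at least $0.15N$ tokens are at distance at least $4\ln M$ from $v$, or at least that many are at this distance to $v$. By symmetry, assume the former. Then the ball $B(t)=\{u:\dist(v,u)\le t\}$ satisfies $\mu(B(t))\le0.9\mu(X)$ for all $t\le3\ln M$.

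Define
\[\mathrm{Vol}(t)=1+\sum_{e=(u,u'):\;u\in B(t)}\hat c_e\min\{\lambda_e,\,t-\dist(v,u)\}.\]
This function is continuous and piecewise linear, and its right derivative is at least $\hat c(\partial^+B(t))$. It is at least $1$ and at most $1+\Phi<M^2$. Its derivative therefore cannot exceed its value on all of $[0,3\ln M]$. So for some $t\le3\ln M$, the set $B=B(t)$ satisfies
\begin{equation}\label{eq:stop}
\hat c(\partial^+B)\le1+\sum_{e=(u,u'):\;u\in B}\hat c_e\lambda_e.
\end{equation}
By Claim~\ref{clm:step}, the right-hand side is at most $1+\Phi(B)$.

Run Dijkstra's algorithm from $v$ until the set $B$ of scanned vertices first satisfies \eqref{eq:stop}, and accept $B$ if $\mu(B)\le0.9\mu(X)$. Since we do not know the right direction, we interleave this search with the same search in the reversed graph. At least one of them accepts, and we stop when the first does. The total work is at most twice the work of that search, and $\mu$ bounds the degrees.
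\end{proof}

When $B$ is split off, the energy $\Phi(B)$ leaves the epoch. By Claim~\ref{clm:budget}, all cuts of the epoch therefore add capacity $O(N\log M)$ to $\Rest$.

\paragraph{Analysis (Correctness).} Suppose no rule applies, and let $S\subseteq X$. Take the coloring from (F2). Let $A$ consist of the nodes whose color differs from that of their parent, together with the roots of color $1$. Telescoping along the paths to the roots gives
\[\mathbf 1_S=\sum_{a\in A}\pm\mathbf 1_{C_a},\qquad\text{where}\qquad\sum_{a\in A}u_a\le\alpha\,\bar w(\partial S).\]
As Rule 3 does not apply, $|b(S)|\le\sum_{a\in A}u_a/(2\alpha)\le\bar w(\partial S)/2$. Hence $\bar w(\partial^+S)\ge\bar w(\partial S)/4$.

The set $S$ is also the symmetric difference of the sets $C_a$ with $a\in A$. The function $\|C\|=\min\{\mu(C),\mu(X\setminus C)\}$ is subadditive under symmetric differences. As Rule 4 does not apply, $\|S\|\le\sum_{a\in A}u_a\le\alpha\,\bar w(\partial S)$. Altogether,
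\[\hat c(\partial^+S)\ge\bar w(\partial^+S)\ge\frac{\|S\|}{4\alpha}.\]

Thus the live edges of $X$ form the required expander. Every vertex has a token, so $X$ is strongly connected. By \eqref{eq:cycles}, the clusters are exactly the strongly connected components of $G\setminus\Rest$. Monotonicity is clear from the algorithm.

\paragraph{Analysis (Set $\Rest$).} Each set $B$ that is split off satisfies $\mu(B)\le9\min\{\mu(B),\mu(X\setminus B)\}$. By Lemma~\ref{lem:halving}, these sets have $O(M\log M)$ tokens in total. An epoch other than the first either starts on such a set, or has size at most $101$ times the number of tokens added and removed in its predecessor. So the sizes $N$ of all epochs sum to $O(M\log M)$. Including the edges with $\hat c_e<1$, we obtain $\hat c(\Rest)=O(M\log^2M)$.

\paragraph{Analysis (Run-time).} We mirror the forest in Euler-tour trees \cite{Tar97}. These let us add a number to all potentials or credits below a node, read a single value, and find a vertex of maximum credit, each in logarithmic time. Additions to a complement use a global offset.

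We store $b(C_a)$ and $\mu(C_a)$ at every node. A change to the forest or to one vertex affects only $O(L\log m)$ of these sums. The candidates for Rules 1 and 3 are kept in lists. For Rule 4, we keep the nodes with $u_a<\mu(C_a)$ in a heap with key $u_a+\mu(C_a)$. The rule applies exactly if the least key is below $\mu(X)$.

By Claims~\ref{clm:budget} and~\ref{clm:ball}, an epoch performs $\tilde O(\alpha^2N)$ operations on the data structures. By Theorem~\ref{thm:forest}, each takes amortized time $m^{1/L+o(1)}(\log m)^{O(L)}$. Summing over the epochs proves Lemma~\ref{lem:norm}, and with it Theorem~\ref{thm:main}.

\end{document}
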